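\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\FF}{\mathcal F}
\newcommand{\M}{\mathsf M}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Onset of chaos for the white-forced damped nonlinear wave equation in three dimensions}
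\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the sensitivity to initial data of the equation
$$
\p_t^2u+\gamma\p_tu-\Delta u+f(u)=\sigma\eta(t,x)
$$
in a bounded domain $D\subset\R^3$ with the Dirichlet condition. The force $\eta$ is white in time and acts on all modes, and the model nonlinearity is $f(u)=mu+u^3$. Under a generic non-resonance condition, we prove that for $\sigma=K\gamma$ the top Lyapunov exponent divided by $\gamma$ has a limit as $\gamma\to0$. The limit is negative for small $K$. For almost every noise it takes arbitrarily large positive values. Thus an arbitrarily weak random force can make the equation chaotic.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $D\subset\R^3$ be a bounded connected domain with smooth boundary. The subject of this paper is the nonlinear wave (NLW) equation
\be\label{nlw}
\p_t^2u+\gamma\p_tu-\Delta u+f(u)=\sigma\eta(t,x),\qquad u|_{\p D}=0,
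\ee
driven by the force
$$
\eta(t,x)=\sum_{j\ge1}b_j\dot\beta_j(t)e_j(x).
$$
The $\beta_j$ are independent Brownian motions, and the $e_j$ are the normalised Dirichlet eigenfunctions, with eigenvalues $\lambda_1<\lambda_2\le\dots$ and $e_1>0$. The hypotheses are listed in \eqref{f1}--\eqref{nr}. They require that the $b_j$ decay at most polynomially, and that the frequencies $\om_j=(\lambda_j+f'(0))^{1/2}$ have no resonances of order four. For the Klein--Gordon nonlinearity $f(u)=mu+u^3$, the conditions on $f$ and $\om_j$ hold in a generic domain for all $m\ge0$ outside a countable set.

Let $\Phi_t$ be the random flow of \eqref{nlw} in the energy space $\HH=H^1_0\times L^2$. It preserves $\HH^1=(H^2\cap H^1_0)\times H^1_0$ and has stationary measures on $\HH^1$. If the initial state $y$ is distributed according to one of them, then by Kingman's theorem the \emph{top Lyapunov exponent}
$$
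\lambda_{\rm top}=\lim_{t\to\infty}t^{-1}\log\|D\Phi_t(y)\|_{\HH\to\HH}
$$
exists almost surely.

\begin{mt}
Assume \eqref{f1}--\eqref{nr}, and let $\sigma=K\gamma$. There is a function $\La(K)$ with $0\le\La(K)\le CK^2$ for which the following holds.
\begin{itemize}
\item[\rm(i)] For any $K,\e>0$, all sufficiently small $\gamma$, and every stationary measure on $\HH^1$, we have almost surely
$$
\bigl|\gamma^{-1}\lambda_{\rm top}-\bigl(\La(K)-\tfrac12\bigr)\bigr|\le\e .
$$
\item[\rm(ii)] Fix $b_2,b_3,\dots$ For all $b_1>0$ outside a set of zero logarithmic capacity, and in particular for almost all $b_1$, the function $\La$ is unbounded. Moreover, for any $L$ the set $\{K^2:\La(K)>L\}$ has infinite Lebesgue measure.
\item[\rm(iii)] If $\La(K)>1/2$ and $\gamma$ is small enough, there is $\lambda>0$ such that for every $y\in\HH^1$ and every non-zero $\xi\in\HH$
$$
\limsup_{t\to\infty}t^{-1}\log|D\Phi_t(y)\xi|_\HH\ge\lambda\quad\text{almost surely}.
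$$
\end{itemize}
\end{mt}

So, for small damping, the exponent is negative when $\sigma/\gamma$ is small, and it becomes positive at noise amplitudes of order $\gamma$. Without the force, all solutions of the damped Klein--Gordon equation tend to zero.

Let us place this result among earlier ones. The ergodic theory of \eqref{nlw} began with Barbu and Da Prato \cite{BD}. Martirosyan \cite{M} proved uniqueness of the stationary measure and exponential mixing in three-dimensional domains, for subcubic $f$ and any $\gamma>0$. The cubic equation was treated by Liu, Wei, Xiang, Zhang and Zhao \cite{LWXZZ} for bounded localised noise, and by Liu and Lu \cite{LL} on the torus for white noise of finite rank. These theorems describe the law of one solution. They do not tell whether two nearby solutions driven by the same force approach each other or separate. Our hypotheses overlap with those of \cite{M}, so the unique mixing measure constructed there can be chaotic.

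In finite dimension, positive exponents are known in several settings. They include small perturbations of planar Hamiltonian systems \cite{BG} and the Hopf normal form with strong shear \cite{CE,B}; see \cite{LY} for the mechanism of shear-induced chaos, which is also the one at work here. The Fisher information method of Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} applies to weakly damped systems such as the Galerkin truncations of the Navier--Stokes equations \cite{BPS}, but its basic identity involves the dimension.

Much less is available for stochastic PDE's. Lagrangian chaos \cite{BBPS2} concerns a finite-dimensional cocycle over the fluid. For the linearised equation itself there are results on negativity \cite{GT}, on finiteness \cite{HPRY}, and a Furstenberg--Khasminskii formula due to Punshon-Smith and Rosati \cite{PR}, who describe positivity as widely open. Chaos has also been established for some deterministic parabolic equations \cite{LWY,C}. We know of no published positive lower bound for the exponent of \eqref{nlw}.

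There are two difficulties. The first is that Lyapunov exponents are only upper semicontinuous. Resonant averaging in the style of Kuksin and Maiocchi \cite{KM} approximates \eqref{nlw} by an effective equation on time intervals of order $1/\gamma$. However, a rare fluctuation of the force might move a growing tangent vector to high frequencies, where it would decay like $e^{-\gamma t/2}$, and the wave equation has no smoothing to bring it back. We show that the noise does bring it back. The key estimate (Proposition \ref{trans}) says that if some vector grows at a nearly maximal rate, then with high probability so does any prescribed vector. Its constants are uniform in $\gamma$ and in the length of the time interval. It is used in an induction on time scales, much as Wegner's estimate \cite{W} is used in the multiscale analysis of Fr\"ohlich and Spencer \cite{FS}. Its proof borrows from \cite{M} the Foia\c s--Prodi feedback combined with the Girsanov theorem.

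The second difficulty is that the effective equation is still infinite-dimensional. After a change of phases, however, its linearisation is a cocycle over a Gaussian process, and $K^2$ and the size of the higher modes enter it as spectral parameters. The exponent is plurisubharmonic in these parameters, and potential theory gives a lower bound that does not see the dimension. The use of subharmonicity goes back to Herman \cite{H}, Craig and Simon \cite{CS}, and Sorets and Spencer \cite{SS}. The argument that produces the exceptional set is of the kind used by Lelong for the growth of entire functions \cite{LG}.

We also indicate what is not proved. We expect that the exceptional set in (ii) is empty and that $\La(K)>1/2$ for all large $K$, but our argument gives neither. The regime $\sigma/\gamma\to\infty$, which includes a fixed force, is not treated. We do not discuss uniqueness of the stationary measure for cubic $f$, and we do not need it.

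Section \ref{s2} contains the hypotheses and reduces the Main Theorem to two statements. Section \ref{s3} deals with a priori bounds and averaging, and Section \ref{s4} with the limiting exponent. The key estimate is proved in Section \ref{s5}, and the induction on scales is carried out in Section \ref{s6}.

\subsection*{Notation}
The norm of $L^2=L^2(D)$ is $\|\cdot\|$, and the same symbol is used for operator norms on this space. Complex $L^2$ is regarded as a real Hilbert space with the scalar product $\langle a,a'\rangle=\re\int_Da\bar a'$. The Lebesgue measure of a set $S\subset\R$ is $|S|$. Constants $C,c>0$ may depend on $D$, $f$, $K$ and $\{b_j\}$, but never on $\gamma$ or on time. The parameter $\gamma$ is always assumed small.

\section{Onset of chaos}\label{s2}
\subsection{Hypotheses and slow variables}
Let $F$ be the primitive of $f$ that vanishes at zero. We assume that $f$ is smooth and
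\be\label{f1}
f(0)=f''(0)=0,\qquad f'''(0)\ne0,\qquad \sup_\R|f^{(n)}|<\infty\ \text{ for } n\ge3,
\ee
\be\label{f2}
uf(u)\ge-\nu_0u^2+\nu|F(u)|\quad\text{for some }\nu>0,\ 0\le\nu_0<\lambda_1 .
\ee
The coefficients of the force satisfy, for some $n_0$,
\be\label{b}
\sum_j\lambda_jb_j^2<\infty,\qquad b_j\ge cj^{-n_0}.
\ee
Put $m=f'(0)$ and $A=-\Delta+m$. This operator is positive by \eqref{f2}, and its eigenvalues are $\om_j^2$. The non-resonance condition is
\be\label{nr}
\begin{gathered}
\pm\om_{j_1}\pm\om_{j_2}\pm\om_{j_3}\pm\om_{j_4}=0\\
\text{only if the terms cancel in pairs with equal indices.}
\end{gathered}
\ee

The Dirichlet spectrum of a generic smooth domain is simple \cite{U}. For such a domain, \eqref{nr} holds for all $m\ge0$ outside a countable set. Indeed, the analytic functions $m\mapsto(\lambda_j+m)^{1/2}$ have different branch points, so they are linearly independent, and each non-trivial relation has isolated solutions. This covers $f(u)=mu+u^3$. By scaling, it also covers $f(u)=\sin u$ in all but countably many of the dilates of $D$ with $\lambda_1>1/4$. In the latter case the stationary measure is unique and exponentially mixing by \cite{M}.

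From now on $\sigma=K\gamma$. We write the solution of \eqref{nlw} as $K\sqrt\gamma\,u(\gamma t)$ and use $t$ for the slow time. Then
\be\label{slow}
\mathcal Lu+g(u)=B\dot W,\qquad \mathcal L=\gamma\p_t^2+\gamma\p_t+\gamma^{-1}A .
\ee
Here $Be_j=b_je_j$, the process $W$ is a cylindrical Wiener process with respect to a filtration $\FF_t$, and
$$
g(u)=K^{-1}\gamma^{-3/2}\bigl(f(K\sqrt\gamma\,u)-mK\sqrt\gamma\,u\bigr).
$$
With $\kappa=K^2f'''(0)/6$, condition \eqref{f1} gives
\be\label{g}
\begin{gathered}
g(0)=g'(0)=g''(0)=0,\qquad g'''(0)=6\kappa,\\
|g'''|\le C,\qquad |g^{(n)}|\le C_n\sqrt\gamma\quad(n\ge4).
\end{gathered}
\ee

Let $\Omega=(A-\gamma^2/4)^{1/2}$. We denote its eigenvalues again by $\om_j$. They differ from those in \eqref{nr} by $O(\gamma^2)$, which changes $e^{i\Omega t/\gamma}$ by $O(\gamma t)$ in operator norm. Let $X^s$ be the complex space with norm $|a|_s=\|\Omega^sa\|$, and let $\Pi_N$ be the projection to the modes with $\om_j\le N$. The variable $a=\Omega u-i\gamma(\p_tu+u/2)$ identifies $\HH$ with $X^0$ and $\HH^1$ with $X^1$. It satisfies
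\be\label{a}
da=\bigl(i\gamma^{-1}\Omega-\tfrac12\bigr)a\,dt+ig(u)\,dt-iB\,dW,\qquad u=\Omega^{-1}\re a .
\ee
A \emph{trajectory} is a solution of \eqref{a} with an $\FF_0$-measurable initial point in $X^1$.

For a real function $V$, set $\M(V)\xi=iV\,\Omega^{-1}\re\xi$. The adjoint operator is $\M(V)^*p=\Omega^{-1}(V\im p)$. The derivative of the flow of \eqref{a} from time $s$ to time $t$ is $e^{-(t-s)/2}J_{s,t}$, where $J_{s,t}$ is the propagator of
\be\label{lin}
\p_t\xi=i\gamma^{-1}\Omega\xi+\M(g'(u))\xi .
\ee
We write $\xi_t=J_{0,t}\xi_0$. In these terms,
\be\label{conv}
\lambda_{\rm top}=\gamma\Bigl(\lim_{t\to\infty}t^{-1}\log\|J_{0,t}\|-\frac12\Bigr).
\ee

Since $H^1\subset L^6$, the norm of $\M(V)$ in $X^0$ and in $X^{-1}$ is at most $C\|V\|_{L^3}$. Hence, in both of these spaces,
\be\label{gam}
\|J_{s,t}^{\pm1}\|\le e^{\Gamma(s,t)},\qquad\Gamma(s,t)=C_0\int_s^t(1+|a_r|_0^2)\,dr .
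\ee
Since $H^2$ is an algebra, for $n=0,1,2$ we also have
\be\label{gain}
|\M(g'(u))\xi|_n\le C|a|_1^2|\xi|_{n-1},\qquad|\M(g'(u))^*p|_{n+1}\le C|a|_1^2|p|_n .
\ee

\subsection{Main result and scheme of its proof}
We now define $\La$. Let $z=\sum z_je_j$ be the stationary Ornstein--Uhlenbeck process
\be\label{ou}
dz_j=-\tfrac12z_j\,dt+b_j\,d\mathrm B_j,
\ee
where the $\mathrm B_j$ are independent complex Brownian motions with $\E|\mathrm B_j(t)|^2=t$. Put
$$
c_{jl}=\frac{2-\delta_{jl}}{\om_j\om_l^2}\int_De_j^2e_l^2\,dx,\qquad
(\mathcal N(z)\zeta)_j=2iz_j\sum_lc_{jl}\re(\bar z_l\zeta_l),
$$
where the $\om_j$ are taken at $\gamma=0$. The $c_{jl}$ are bounded, because $\|e_j\|_{L^3}^2\le C\om_j$ and $\|e_l\|_{L^6}^2\le C\om_l^2$. Thus $\mathcal N(z)$ is a compact operator in $X^0$ with
\be\label{nil}
\|\mathcal N(z)\|\le C|z|_0^2,\qquad\mathcal N(z)^2=0 .
\ee
Let $Y_{s,t}$ be the propagator of $\p_t\zeta=k\,\mathcal N(z_t)\zeta$, where $k=3\kappa/8=K^2f'''(0)/16$, and set
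$$
\La=\La(K)=\lim_{t\to\infty}t^{-1}\,\E\log\|Y_{0,t}\| .
$$
The operator $Y_{0,t}-I$ is compact, so $\|Y_{0,t}\|\ge1$. Together with \eqref{nil}, this gives $0\le\La\le CK^2$. In view of \eqref{conv}, the Main Theorem is a consequence of the next two results.

\begin{theorem}\label{T1}
For any $K,\e>0$ and all sufficiently small $\gamma$, the following holds.
\begin{itemize}
\item[\rm(a)] If $\La>0$, then for any $a_0\in X^1$ and any non-zero $\xi_0\in X^0$ we have $\limsup_{t\to\infty}t^{-1}\log|\xi_t|_0\ge\La-\e$ almost surely.
\item[\rm(b)] For any stationary trajectory, $\bigl|\lim_{t\to\infty}t^{-1}\log\|J_{0,t}\|-\La\bigr|\le\e$ almost surely.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
The function $\La(K)$ has property {\rm(ii)} of the Main Theorem.
\end{theorem}

\noindent{\it Scheme of the proof.}
Theorem \ref{T2} involves only the Gaussian cocycle $Y$ and is proved in Section \ref{s4}. The proof of Theorem \ref{T1} is organised around the event
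$$
\UU(T,\e)=\Bigl\{\|J_{s,t}\|\le e^{\La(t-s)+\e T}\text{ for }0\le s\le t\le T,\ \ \|J_{0,T}\|\ge e^{(\La-\e)T}\Bigr\}.
$$
Averaging shows that it is likely when $T$ is large and fixed and $\gamma\to0$. We must show that it is likely for fixed $\gamma$ and all large $T$.

Proposition \ref{trans} says that on $\UU(T,\e)$ a prescribed vector is very likely to grow, even if its frequency is as large as $e^{\e T}$. A vector can grow only at times when its frequency is bounded. So a vector that has escaped to high frequencies returns, with a probability close to one on each of a geometric sequence of time scales. The mean length of its excursions is then small, and this in turn makes $\UU$ likely on the next scale.

\section{Large time estimates and averaging}\label{s3}
\subsection{Bounds uniform in the damping}
The following proposition is proved in the appendix.
\begin{proposition}\label{apriori}
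There are $C_1,n_1,c,C>0$ such that for any $a_0\in X^1$, $t\ge0$ and $x\ge1$
\begin{gather}
\E\sup_{[t,t+1]}|a|_1^4\le C_1\bigl(1+e^{-ct}|a_0|_1^{n_1}\bigr),\label{mom}\\
\PP\bigl\{\Gamma(0,s)>C(s+x+|a_0|_0^4)\text{ for some }s\ge0\bigr\}\le e^{-x}.\label{exp}
\end{gather}
\end{proposition}

Call a trajectory \emph{tame} if $\E\sup_{[t,t+1]}|a|_1^4\le2C_1$ for all $t\ge0$. By \eqref{mom}, the trajectory issued from a point $a_0$ is tame when observed from the time $C\log(2+|a_0|_1)$ on. The Bogolyubov--Krylov argument in $X^0$ and Fatou's lemma give a stationary measure on $X^1$. Every stationary trajectory is tame: truncate the left-hand side of \eqref{mom} and let $t\to\infty$.

We shall twice use the following consequence of the Dyson series. Suppose that a propagator satisfies $\|J_{s,t}\|\le Re^{\La(t-s)}$ on some interval. Add to its generator a term $P(t)$ with $\varrho=\int\|P(t)\|\,dt\le1/(2R)$. Then the new propagator $J'$ satisfies
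\be\label{dyson}
\|J'_{s,t}\|\le2Re^{\La(t-s)},\qquad\|J'_{s,t}-J_{s,t}\|\le2R^2\varrho\,e^{\La(t-s)}.
\ee

\subsection{Growth on a fixed time interval}
\begin{proposition}\label{fixed}
For any $\e,\delta>0$ there is $T_0$ with the following property. If $T\ge T_0$ and $\gamma\le\gamma_0(T,\e,\delta)$, then $\PP(\UU(T,\e))\ge1-\delta$ for every tame trajectory.
\end{proposition}

\begin{proof}
By Chebyshev's inequality, we may assume that $a_0$ is deterministic and $|a_0|_1\le\rho=\rho(\delta)$. This ball is compact in $X^0$. So it suffices to consider a sequence $\gamma\to0$ along which $a_0$ converges in $X^0$.

\step1 (Averaging.) Fix $T$, and let $y_t=e^{-i\Omega t/\gamma}a_t$. By \eqref{g} and \eqref{mom}, up to an error that vanishes in probability,
$$
y_t=y_0+\int_0^t\bigl(-\tfrac12y_r+\Psi(y_r,r/\gamma)\bigr)dr-i\int_0^te^{-i\Omega r/\gamma}B\,dW,
$$
where $\Psi(y,t)=i\kappa e^{-i\Omega t}(\Omega^{-1}\re e^{i\Omega t}y)^3$ and $\Omega$ may be taken at $\gamma=0$. Likewise, $e^{-i\Omega t/\gamma}J_{0,t}$ has the generator $\p_y\Psi(y_t,t/\gamma)$, up to a vanishing error. The laws of $y$ are tight in $C([0,T];X^0)$, by \eqref{mom} and the equation. The stochastic integral converges in law to $\sum b_j\mathrm B_je_j$, as one sees from its covariance.

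The maps $\Psi$ and $\p_y\Psi$ are locally Lipschitz in $y\in X^0$, uniformly in $t$. If $y$ is a finite combination of the $e_j$, then by \eqref{gain} they are uniform limits of trigonometric polynomials in $t$, in $X^0$ and in operator norm respectively. Hence they are almost periodic in $t$ for every $y$. Expanding the cube and using \eqref{nr}, we find that their mean values are $\bar\Psi$ and $\p_y\bar\Psi$, where
$$
\bar\Psi(y)_j=ik\,y_j\sum_lc_{jl}|y_l|^2 .
$$
Approximating a path by step functions, we see that
$$
\sup_{t\le T}\Bigl\|\int_0^t\bigl(\Psi(y_r,r/\gamma)-\bar\Psi(y_r)\bigr)dr\Bigr\|\to0
$$
uniformly for $y$ in any compact subset of $C([0,T];X^0)$. The same is true for $\p_y\Psi$ in operator norm.

It follows that $y$ converges in law to the unique solution of
\be\label{eff}
dy_j=\bigl(-\tfrac12y_j+\bar\Psi(y)_j\bigr)dt+b_j\,d\mathrm B_j .
\ee
An integration by parts in the Duhamel formula then shows that $e^{-i\Omega t/\gamma}J_{0,t}$ converges in law, uniformly in operator norm, to the propagator generated by $\p_y\bar\Psi(y_t)$.

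\step2 (Change of phases.) Let $\phi_j(t)=k\int_0^t\sum_lc_{jl}|y_l|^2dr$. By L\'evy's characterisation of Brownian motion, $z_j=e^{-i\phi_j}y_j$ solves \eqref{ou} with new Brownian motions and with $z(0)=y(0)$. The same unitary transformation turns the generator $\p_y\bar\Psi(y)$ into $k\mathcal N(z)$. Thus the norms $\|J_{s,t}\|$, $0\le s\le t\le T$, converge jointly in law to the norms of the propagator $Y'_{s,t}$ built on this process $z$. It remains to prove that, for every $\e>0$, the propagator $Y'$ satisfies the inequalities defining $\UU(T,\e)$ with probability tending to $1$ as $T\to\infty$, uniformly in $|z(0)|_0\le C\rho$.

\step3 (The limiting cocycle.) Consider first the stationary propagator $Y$. The lower bound is Kingman's theorem. For the upper bound, choose $n$ with $\E\log\|Y_{0,n}\|\le(\La+\e/2)n$, and cut $[s,t]$ at the multiples of $n$. By Birkhoff's theorem, the complete blocks contribute at most $(\La+\e/2)(t-s)+o(T)$ to $\log\|Y_{s,t}\|$, uniformly in $s$ and $t$. The two end pieces contribute $o(T)$.

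Now couple $z$ with the stationary process, so that their difference decays like $e^{-t/2}$. Let $t_0=\e_1T$. With probability tending to $1$, the two generators differ by at most $e^{-t_0/3}$ in $L^1(t_0,\infty)$, and $\|(Y'_{s,t})^{\pm1}\|\le e^{C\e_1T}$ for $s\le t\le t_0$. Use the bounds for $Y$ on $[t_0,T]$ with $R=e^{\e_1T/12}$, and apply \eqref{dyson}. This gives the required inequalities for $Y'$ with $\e=C\e_1$.
\end{proof}

\section{The limiting exponent}\label{s4}
In this section we prove Theorem \ref{T2}. Let $z$ be the stationary process \eqref{ou} with coefficients $(1,b_2,b_3,\dots)$, and put $z^\theta=z_1e_1+\theta\sum_{j\ge2}z_je_j$. The operator $k\mathcal N(z^\theta)$ is a polynomial in $(k,\theta)$. Passing to the complexification of the real Hilbert space $X^0$, we allow $k$ and $\theta$ to be complex. We denote the resulting exponent by $\La(k,\theta)$. Since $\mathcal N$ is quadratic, the exponent for the coefficients $(b_1,b_2,\dots)$ is $\La(kb_1^2,1/b_1)$.

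The propagator is an entire function of $(k,\theta)$. Hence $2^{-n}\E\log\|Y_{0,2^n}\|$ is a decreasing sequence of continuous plurisubharmonic functions. Its limit $\La(k,\theta)$ is therefore plurisubharmonic on $\C^2$, and
\be\label{lin-k}
0\le\La(k,\theta)\le C|k|(1+|\theta|^2).
\ee
For real $k$ and $\theta$ we have $\La(-k,\theta)=\La(k,\theta)$, because $z$ and $\bar z$ have the same law.

\step1 \emph{For real $\theta$, we have $\La(k,\theta)\le C_\theta(1+|k|)^{9/10}$ for all $k\in\C$.}

Write $\mathcal N_r=\mathcal N(z_r^\theta)$, and use the norm $|\zeta|_*=|\zeta|_0+\epsilon^{-1}|\mathcal N_0\zeta|_0$. Since $\mathcal N_0^2=0$, the operator $\mathcal N_0$ has norm at most $\epsilon$ in it. Passing between the two norms costs at most the factor $Q=1+\epsilon^{-1}\|\mathcal N_0\|$. Therefore
$$
\log\|Y_{0,t}\|\le\log Q+|k|t\Bigl(\epsilon+Q\sup_{r\le t}\|\mathcal N_r-\mathcal N_0\|\Bigr).
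$$
For $t\le1$, the supremum has second moment at most $C_\theta t$. By subadditivity, $\La\le t^{-1}\E\log\|Y_{0,t}\|$. Taking $t=|k|^{-4/5}$ and $\epsilon=t^{1/4}$, we obtain $\La\le C_\theta|k|^{4/5}\log|k|$ for $|k|\ge2$.

\step2 \emph{The function $\La(\cdot,0)$ is unbounded on $\C$.}

For $\theta=0$ only the first mode moves. Regard $z_1$ as a vector in $\R^2$, and let $\mathsf J$ be the rotation through $\pi/2$. The equation becomes $\p_t\zeta=2kc_{11}\mathsf Jz_1z_1^{\rm T}\zeta$ with $\zeta\in\C^2$. For $k=i$, the Hermitian form $H(\zeta)=\zeta^*(i\mathsf J)\zeta$ satisfies
$$
\p_tH(\zeta_t)=4c_{11}|z_1^{\rm T}\zeta_t|^2 .
$$
If the right-hand side vanishes on $[0,1]$ and $\zeta_0\ne0$, then $\zeta$ is constant and $z_1$ stays on a line. This has probability zero. Hence $H(\zeta_1)\ge H(\zeta_0)+\varsigma|\zeta_0|^2$, where $\varsigma>0$ is a function of the path of $z_1$ on $[0,1]$.

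Since $|H(\zeta)|\le|\zeta|^2$, we get $H(\zeta_1)\ge(1+\varsigma)H(\zeta_0)$ whenever $H(\zeta_0)>0$. Birkhoff's theorem gives $\La(i,0)\ge\frac12\E\log(1+\varsigma)>0$. As $\La(0,0)=0$, the subharmonic function $\La(\cdot,0)$ is not constant, and by Liouville's theorem it is unbounded.

\step3 \emph{The set $\Theta=\{\theta>0:\La(\cdot,\theta)\equiv0\text{ on }\C\}$ has zero capacity.}

Put $S(s,\theta)=\max_{|k|=e^s}\La(k,\theta)$. This function is non-decreasing in $s$, and $(w,\theta)\mapsto S(\re w,\theta)$ is plurisubharmonic. In particular, $\Theta$ is a Borel set. If it has positive capacity, then so does some compact subset $E$.

Take a disc $\mathbb D$ that contains $E$ and is centred at the origin. Let $h$ be the harmonic measure of $E$ in $\mathbb D\setminus E$. Then $0<h\le1$, and $h\to0$ on $\p\mathbb D$ (see \cite{R}). Locally $h$ is the real part of a holomorphic function, so $\theta\mapsto S(sh(\theta),\theta)$ is subharmonic in $\mathbb D\setminus E$ for every $s>0$. By upper semicontinuity, its upper limit at a point $\theta_0\in E$ is at most $S(s,\theta_0)=0$. By \eqref{lin-k}, its upper limit on $\p\mathbb D$ is bounded by a constant independent of $s$. The maximum principle shows that $S(sh(0),0)$ is bounded in $s$. This contradicts Step 2.

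\step4 Let $\theta>0$, and suppose that for some $L$ the set $Z=\{x\in\R:\La(x,\theta)>L\}$ has finite measure. By Step 1 and the Phragm\'en--Lindel\"of principle, $\La(\cdot,\theta)$ is majorised in the upper and lower half-planes by its Poisson integral. Using \eqref{lin-k}, we find for $y>0$
$$
\La(\pm iy,\theta)\le L+C_\theta\int_Z\frac{|x|\,y}{x^2+y^2}\,dx\le L+C_\theta|Z| .
$$
The same principle in the left and right half-planes shows that $\La(\cdot,\theta)$ is bounded on $\C$. Hence it is constant, and $\theta\in\Theta$.

So for $\theta\notin\Theta$ the symmetric set $Z$ has infinite measure for every $L$. The map $\theta\mapsto1/\theta$ preserves sets of zero capacity, and Theorem \ref{T2} follows.\qed

\section{Growth of a prescribed vector}\label{s5}
In this section $\La>0$.

\begin{proposition}\label{trans}
There are $\e_*,C_*>0$ with the following property. For any $\e\le\e_*$ and $\delta>0$ there are $T_0,\gamma_0>0$ such that, if $T\ge T_0$ and $\gamma\le\gamma_0$, then
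$$
\PP\Bigl(\UU(T,\e)\cap\bigl\{|\xi_0|_{-1}\ge e^{-\e T}|\xi_0|_0,\ \ |\xi_T|_0\le e^{(\La-C_*\e)T}|\xi_0|_0\bigr\}\Bigr)\le\delta
$$
for every tame trajectory and every $\FF_0$-measurable $\xi_0\neq0$.
\end{proposition}

It is essential that $\gamma_0$ does not depend on $T$. Throughout the proof we set $R=e^{\e T}$ and assume that $|\xi_0|_0=1$ and $|\xi_0|_{-1}\ge R^{-1}$. In expressions such as $R^C$, the exponent is independent of $\e$, $\delta$, $T$ and $\gamma$. Since $T$ is large, the number $T$ and any constant that depends only on $\e$ and $\delta$ are at most $R$.

For $p_T\in X^0$, the function $p_t=J_{t,T}^*p_T$ solves the adjoint equation
\be\label{adj}
\p_tp=i\gamma^{-1}\Omega p-\M(g'(u))^*p .
\ee

\subsection{A time at which the adjoint solution is smooth}
\begin{lemma}\label{time}
There is $\rho=\rho(\delta)$ such that the following holds on $\UU(T,\e)$, outside an event of probability $\delta/2$. We have $\sup_{[0,T]}|a|_1\le R$. Moreover, there are a unit vector $p_T\in X^0$ and a time $t_*\in[0,T-1]$ such that
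\begin{gather}
|p_{t_*}|_3\le\rho^3|p_{t_*}|_0,\qquad|p_{t_*}|_0\ge R^{-C}e^{\La T},\label{t1}\\
|a_t|_1\le\rho,\quad|\xi_t|_0\le R^C,\quad|\xi_t|_{-1}\ge R^{-C}\quad\text{for }t\in[t_*,t_*+1].\label{t2}
\end{gather}
\end{lemma}

\begin{proof}
The bound $\sup_{[0,T]}|a|_1\le R$ fails with probability at most $CTR^{-4}$. Assume that it holds. The Duhamel formula and \eqref{gain} give
$$
\|(I-\Pi_N)J_{0,T}\|\le1+N^{-1}R^Ce^{\La T}.
$$
We may assume that $\e_*<\La/2$. Then $\|\Pi_NJ_{0,T}\|\ge\frac12R^{-1}e^{\La T}$ for some $N=R^C$. So there is a unit vector $p_T$ with $|p_T|_3\le R^C$ and $|p_0|_0\ge R^{-2}e^{\La T}$.

On $\UU(T,\e)$ we have $|p_t|_0\le Re^{\La(T-t)}$. Three applications of the Duhamel formula for \eqref{adj} and of \eqref{gain} give $|p_t|_3\le R^Ce^{\La(T-t)}$. Hence $|p_{t_1}|_3\le R^{-1}|p_0|_3$ for $t_1=C\log R$ with a suitable $C$. If $\e_*$ is small, then $t_1\le T-1$.

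Let $\rho_t=\sup_{[t,t+1]}|a|_1$. By \eqref{gain},
$$
-\p_t\log|p_t|_3\le C|a_t|_1^2\,|p_t|_2/|p_t|_3 .
$$
Suppose that no $t\in[0,t_1]$ satisfies both $\rho_t\le\rho$ and $|p_t|_3\le\rho|p_t|_2$. Then
$$
\log R\le C\int_0^{t_1}\rho_t^2\bigl(\rho^{-1}+\mathbf 1_{\rho_t>\rho}\bigr)dt .
$$
The right-hand side has mean at most $Ct_1/\rho$. So this happens with probability at most $C/\rho$, which is less than $\delta/4$ for large $\rho$.

Otherwise, let $t_*$ be such a time. Interpolation gives the first inequality in \eqref{t1}. By \eqref{exp} and tameness, $\Gamma(0,t_1+1)\le C\log R$ with probability tending to $1$ as $T\to\infty$. The remaining inequalities now follow from \eqref{gam}.
\end{proof}

\subsection{Non-degeneracy of the fourth variation}
Fix $\chi\in C_0^\infty(-1,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,1]$. An \emph{elementary function} is a function supported in $0<t<T$ of one of the forms
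$$
\chi(t/h-l)\cos(\om_jt/\gamma)\,e_j(x),\qquad\chi(t/h-l)\sin(\om_jt/\gamma)\,e_j(x),
$$
where $h$ is a negative power of $2$ and $l$ is an integer. Its \emph{size} is $\max(h^{-1},\om_j)$.

Let $J_{s,t}[v]$ be the propagator of \eqref{lin} with $u$ replaced by $v$. We write $D^nJ_{s,t}$ for the derivatives of $\ph\mapsto J_{s,t}[u+\ph]$ at $\ph=0$. By the Duhamel formula,
\be\label{var}
D^2J_{s,t}(\ph,\ph')=\int_s^tJ_{r,t}\,\M\bigl(g'''(u)\ph\ph'\bigr)J_{s,r}\,dr+\mathcal R .
\ee
Here $\mathcal R$ is the sum of two time-ordered double integrals, each of which contains both $\M(g''(u)\ph)$ and $\M(g''(u)\ph')$.

\begin{lemma}\label{nondeg}
Suppose that \eqref{t1} and \eqref{t2} hold, and that $\gamma\le\gamma_0(\rho)$. Then there are elementary functions $\ph_1,\dots,\ph_4$ of size at most $R^C$ such that
$$
\bigl|\langle p_T,D^4J_{0,T}(\ph_1,\ph_2,\ph_3,\ph_4)\xi_0\rangle\bigr|\ge R^{-C}e^{\La T}.
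$$
\end{lemma}

\begin{proof}
Two of the variations turn the adjoint solution into one that is close to the first mode, which has no zeros in $D$. The other two then produce the integral of a square.

\step1 (Variation of the adjoint solution.) Let $\hat p=p_{t_*}/|p_{t_*}|_0$, with Fourier coefficients $\hat p_j$. Let $h_0\le1/8$ be a power of $2$, to be chosen depending on $\rho$, and let $t_0$ be the first multiple of $h_0$ after $t_*$. Put $\chi_0(t)=\chi((t-t_0)/h_0-5)$, which is supported in $(t_0+4h_0,t_0+7h_0)$. Let $\psi_n^c$ and $\psi_n^s$ be the two elementary functions with cut-off $\chi_0$ and mode $n$. For $t_*\le t\le t_0+4h_0$, define
$$
q_t=|p_{t_*}|_0^{-1}\bigl(D^2J_{t,T}(\psi_1^c,\psi_n^c)-D^2J_{t,T}(\psi_1^s,\psi_n^s)\bigr)^*p_T .
$$
This function solves \eqref{adj} on that interval.

By \eqref{gain} and \eqref{t2}, the adjoint propagators within $[t_*,t_*+8h_0]$ differ from the free ones by $O(h_0)$ in the operator norm of $X^3$. Also $g'''(u)=6\kappa+O(\sqrt\gamma)$ in $H^2$. So \eqref{var} gives, in $X^3$,
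\begin{multline*}
q_t=6\kappa\int\chi_0^2(r)\cos\frac{(\om_1+\om_n)r}{\gamma}\;e^{i\Omega(t-r)/\gamma}\,\Omega^{-1}\Bigl(e_1e_n\im\bigl(e^{i\Omega(r-t_*)/\gamma}\hat p\bigr)\Bigr)dr\\
+O(h_0^2+\sqrt\gamma),
\end{multline*}
with constants that depend on $\rho$ and $n$.

The integral is a uniformly bounded map from $X^2$ to $X^3$, and $\hat p$ lies in the set $\mathcal K=\{|p|_0=1,\ |p|_3\le\rho^3\}$, which is compact in $X^2$. Hence, as $\gamma\to0$, we may truncate to finitely many modes and discard the oscillating terms, uniformly in $\hat p$, $t_*$ and $t$. The contribution of the mode $j$ of $\hat p$ to the mode $l$ of $q$ has the frequencies $\pm\om_j-\om_l\pm(\om_1+\om_n)$. By \eqref{nr}, one of them vanishes only if $\{j,l\}=\{1,n\}$. We obtain
\be\label{q}
q_t=h_0c_n\,e^{i\Omega(t-t_*)/\gamma}v_n(\hat p)+O(h_0^2)+o(1)\quad\text{in }X^3,
\ee
where $|c_n|=\frac32|\kappa|\int\chi^2dt\int e_1^2e_n^2\,dx>0$ and
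$$
v_1(\hat p)=\om_1^{-1}\overline{\hat p_1}\,e_1,\qquad
v_n(\hat p)=\om_1^{-1}\overline{\hat p_n}\,e_1+\om_n^{-1}\overline{\hat p_1}\,e_n\quad(n\ge2).
$$

If $n$ is the least index with $\hat p_n\ne0$, then $v_n(\hat p)$ is a non-zero multiple of $e_1$. By compactness, for any $\epsilon>0$ there are finitely many indices and a constant $c_\rho>0$ with the following property. For each $\hat p\in\mathcal K$, one of these indices gives a vector $v_n(\hat p)$ whose first coefficient has modulus at least $c_\rho$ and whose remaining part is at most $\epsilon$ times this modulus in $X^3$.

Now $X^3\subset C^1(\bar D)$, and $e_1(x)\ge c\operatorname{dist}(x,\p D)$ by Hopf's lemma. Therefore $|v(x)|\le C|v|_3\,e_1(x)$ for every $v\in X^3$. We choose $\epsilon$, then $h_0$, and then $\gamma_0$ small. From \eqref{q} we get numbers $Q\ge R^{-1}$ and $\phi\in\R$ such that
\be\label{pos}
|\im q_t(x)|\ge Q\bigl(|\sin(\om_1t/\gamma+\phi)|-\tfrac1{50}\bigr)e_1(x),\qquad|q_t|_3\le R,
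\ee
for $t_0\le t\le t_0+4h_0$.

\step2 (Overlap.) Let $w=\Omega^{-1}\re\xi$ and $I=[t_0+h_0,t_0+2h_0]$. We claim that
\be\label{overlap}
\int_I\|w\im q\|^2dt\ge R^{-C}.
\ee
Consider a subinterval of length $2\pi\gamma/\om_1$, and denote by $\xi$ the initial value of the solution on it. There the solution differs from a free wave by $O(\gamma)|\xi|_{-1}$ in $X^{-1}$. For the free wave we have $\|w\|\le|\xi|_{-1}$, and the mean of $\|w\|^2$ is at least $\frac12(1-\frac1{2\pi})|\xi|_{-1}^2$. So for small $\gamma$ we have $\|w\|^2\ge|\xi|_{-1}^2/8$ on at least one sixth of the subinterval.

The sine in \eqref{pos} has modulus less than $1/25$ on less than one thirtieth of the subinterval. By Hardy's inequality,
$$
\|w\|^2\le\|e_1w\|\,\|w/e_1\|\le C\|e_1w\|\,|\xi_t|_0 .
$$
In view of \eqref{t2} and \eqref{pos}, it follows that $\|w\im q\|\ge R^{-C}$ on at least one tenth of the subinterval. Since $\gamma\ll h_0$, this proves \eqref{overlap}.

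\step3 (Variation of the forward solution.) Let $h\le h_0/2$ be a power of $2$. By \eqref{overlap}, there is an interval $[lh,(l+1)h]\subset I$ on which the integral of $\|w\im q\|^2$ is at least $hR^{-C}$. Put $\chi_1(t)=\chi(t/h-l)$, $N=1/h$, and
$$
y^-=\Omega^{-1}\re\bigl(e^{i\Omega(t-lh)/\gamma}\Pi_N\xi_{lh}\bigr),\qquad
y^+=\im\bigl(e^{i\Omega(t-lh)/\gamma}\Pi_Nq_{lh}\bigr).
$$
On the support of $\chi_1$, the functions $y^\pm$, $w$ and $\im q$ are bounded by $R^C$ in $H^1$, and
$$
\|y^--w\|+\|y^+-\im q\|\le hR^C .
$$
Here $C$ does not depend on $h$. Hence $\|y^-y^+-w\im q\|_{L^{3/2}}\le hR^C$ and $\|w\im q\|_{L^3}\le R^C$.

Let $t'=t_0+4h_0$. The double integrals in \eqref{var} contribute $O(h^2R^C)$, so
$$
\langle q_{t'},D^2J_{0,t'}(\chi_1y^-,\chi_1y^+)\xi_0\rangle=\iint\chi_1^2\,g'''(u)\,(w\im q)^2\,dx\,dt+O(h^2R^C).
$$
For small $\gamma$ we have $g'''(u)/\kappa\ge1$ on the support of $\chi_1$, by \eqref{g} and \eqref{t2}. So the integral has modulus at least $hR^{-C}$. We fix $h$ of order $R^{-C'}$, with $C'$ so large that the integral is at least twice the error.

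By Weyl's law, $\chi_1y^\pm$ are combinations of at most $R^C$ elementary functions of size at most $R^C$, with coefficients at most $R^C$. Thus there are two such functions $\ph_1,\ph_2$ with
$$
|\langle q_{t'},D^2J_{0,t'}(\ph_1,\ph_2)\xi_0\rangle|\ge R^{-C}.
$$
They are supported before $t'$, while the $\psi$'s are supported after $t'$. Therefore
$$
D^4J_{0,T}(\ph_1,\ph_2,\psi,\psi')=D^2J_{t',T}(\psi,\psi')\,D^2J_{0,t'}(\ph_1,\ph_2).
$$
The lemma now follows from the definition of $q$ and from \eqref{t1}.
\end{proof}

\subsection{Proof of Proposition \ref{trans}}
Let $\mathcal T$ be the set of all sums $\pm\ph_1\pm\dots\pm\ph_4$ of elementary functions whose size obeys the bound in Lemma \ref{nondeg}. This is a deterministic set with at most $R^C$ elements. For $\ph\in\mathcal T$, let $E_\ph$ be the set of paths $a$ on $[0,T]$ such that
\begin{gather*}
\sup_{[0,T]}|a|_1\le R,\qquad\|J_{s,t}\|\le Re^{\La(t-s)}\quad(0\le s\le t\le T),\\
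|\xi_T|_0\le R^{-C_*}e^{\La T},\qquad|D^4J_{0,T}(\ph,\ph,\ph,\ph)\xi_0|_0\ge R^{-C_2}e^{\La T}.
\end{gather*}
By Lemmas \ref{time} and \ref{nondeg} and the polarisation identity, there is $C_2$ for which the event in the proposition is covered by the events $\{a\in E_\ph\}$, up to probability $\delta/2$. It remains to bound the probability of each of these events. We condition on $\FF_0$ and fix $\ph$.

\step1 (A family of shifted trajectories.) Let $N=R^{C_3}$ and $s_0=R^{-C_4}$, where $C_3$ and then $C_4$ will be chosen large. In particular, $\Pi_N\ph=\ph$. Let $\vartheta$ be the minimum of $T$ and the first time at which $|a|_1\ge2R$. For $0\le s\le s_0$ and $t\le\vartheta$, put $u^s=u+s\ph+v^s$, where $v^s$ solves
$$
\mathcal Lv^s+(I-\Pi_N)\bigl(g(u+s\ph+v^s)-g(u)\bigr)=0
$$
with zero initial data. The variable $d=\Omega v^s-i\gamma(\p_tv^s+v^s/2)$ satisfies
$$
\p_td=\bigl(i\gamma^{-1}\Omega-\tfrac12\bigr)d+i(I-\Pi_N)\bigl(g(u^s)-g(u)\bigr).
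$$

The function $v^s$ contains only frequencies above $N$. So, as long as $|d|_1\le1$,
$$
|g(u^s)-g(u)|_1\le CR^2\bigl(sR^C+N^{-1}|d|_1\bigr).
$$
For $N\ge R^3$ the last term is absorbed by the damping, and we get $|d|_1\le sR^C$ for all $t\le\vartheta$. The derivatives $\p_s^nd$ solve the linearised equation, with sources that are products of lower derivatives. The same absorption and the algebra property of $H^2$ give $|\p_s^nd|_1\le R^C$ for $n\le5$. Consequently
\be\label{res}
\|\p_s^nv^s\|_{H^2}\le R^C,\qquad\|\p_s^nv^s\|_{H^1}\le R^CN^{-1}\qquad(n\le5),
\ee
where $C$ does not depend on $N$.

The function $u^s$ solves \eqref{slow} with $\dot W$ replaced by $\dot W+\mathsf h^s$, where
$$
\mathsf h^s=B^{-1}\bigl(s\mathcal L\ph+\Pi_N(g(u^s)-g(u))\bigr).
$$
For an elementary function $\tilde\chi(t)y(t,x)$ with cut-off $\tilde\chi$, the singular terms in $\mathcal L$ cancel:
$$
\mathcal L(\tilde\chi y)=\gamma\bigl(\tilde\chi''y+2\tilde\chi'\p_ty+\tilde\chi'y+\tilde\chi\,\p_ty+\tilde\chi y/4\bigr),\qquad\gamma\|\p_ty\|\le\om_j .
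$$
Thus $\|\mathcal L\ph\|\le R^C$ uniformly in $\gamma$. By \eqref{b} and Weyl's law, $\|\mathsf h^s\|\le sR^CN^C$.

Set $\mathsf h^s=0$ after the time $\vartheta$. If $C_4$ is large, then $\int_0^T\|\mathsf h^s\|^2dt\le1$. Let $a^s$ be the trajectory issued from $a_0$ and driven by $W+\int\mathsf h^s\,dt$. The shift is adapted, and its Girsanov density has second moment at most $e$. By the Cauchy--Schwarz inequality,
\be\label{gir}
\PP\{a\in E_\ph\}^2\le e\,\PP\{a^s\in E_\ph\},\qquad0\le s\le s_0 .
\ee

\step2 (Few shifts are bad.) Fix a realisation of the noise, and let $S=\{s\le s_0:a^s\in E_\ph\}$. Suppose that $S$ contains a point $s_1$. Since $|a^{s_1}-a|_1\le1$ up to the time $\vartheta$, we must have $\vartheta=T$. Let $p$ be a unit vector that realises the norm in the last condition defining $E_\ph$, for the path $a^{s_1}$. Put
$$
G(s)=e^{-\La T}\langle p,J_{0,T}[u^s]\xi_0\rangle .
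$$

By \eqref{res}, the derivatives of $g'(u^s)$ in $s$ up to order five are bounded by $R^C$ in $L^\infty$. If $C_4$ is large, then \eqref{dyson} gives $\|J_{r,t}[u^s]\|\le2Re^{\La(t-r)}$ for all $s\le s_0$. Differentiating the Duhamel formula, we obtain $|G^{(5)}|\le R^C$ on $[0,s_0]$.

Compare $G^{(4)}(s_1)$ with the fourth derivative of $e^{-\La T}\langle p,J_{0,T}[u^{s_1}+s\ph]\xi_0\rangle$ at $s=0$. Their difference is a finite sum of iterated integrals, each of which contains a factor $\p_s^nv^s$. We estimate this factor in $L^3$ by \eqref{res}, and find that the difference is at most $R^CN^{-1}$. Choosing $C_3$ and then $C_4$ large, we conclude that $|G^{(4)}|\ge\frac12R^{-C_2}$ on $[0,s_0]$.

If $|G^{(4)}|\ge\mu$ on an interval, then the set where $|G|\le\mu'$ has measure at most $C(\mu'/\mu)^{1/4}$; see \cite{CCW}. On $S$ we have $|G|\le R^{-C_*}$. Hence $|S|\le CR^{(C_2-C_*)/4}$.

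\step3 We integrate \eqref{gir} over $s\in[0,s_0]$ and use Fubini's theorem. This gives
$$
\PP\{a\in E_\ph\}^2\le CR^{C_4+(C_2-C_*)/4}.
$$
Neither $C_2$, nor $C_4$, nor the bound for the cardinality of $\mathcal T$ depends on $C_*$. So for large $C_*$ the sum of these probabilities over $\ph\in\mathcal T$ is at most $R^{-1}\le\delta/2$. Proposition \ref{trans} is proved.\qed

\section{Proof of Theorem \ref{T1}}\label{s6}
Until the last subsection we assume that $\La>0$. We use a large number $\rho$, unrelated to the one in Section \ref{s5}, a small number $\alpha$, and a block length $\ell$. The number $\ell$ is chosen after $\rho$ and $\alpha$, and $\gamma$ is chosen last.

\subsection{Good pairs}
Call a pair $(a,\xi)$ \emph{good} if $|a|_1\le\rho$ and $0<|\xi|_0\le\rho|\xi|_{-1}$. Call a time $t$ good if the pair $(a_t,\xi_t)$ is good. By \eqref{gain},
$$
\p_t\log|\xi_t|_0\le C|a_t|_1^2\,|\xi_t|_{-1}/|\xi_t|_0 .
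$$
At a time that is not good, the right-hand side is at most $C|a_t|_1^2(\rho^{-1}+\mathbf 1_{|a_t|_1>\rho})$. For a tame trajectory this quantity has mean at most $C/\rho$. Hence, for any $t\ge0$ and $S>0$,
\be\label{ret}
\PP\bigl\{[t,t+S]\text{ contains no good time},\ \ |\xi_{t+S}|_0\ge e^{\La S/2}|\xi_t|_0\bigr\}\le C/\rho .
\ee

\begin{lemma}\label{block}
Let $\rho$ and $\alpha$ be given, let $\ell$ be large enough, and let $\gamma\le\gamma_0(\rho,\alpha,\ell)$. Then for any good initial pair, with probability at least $1-\alpha$,
\be\label{reg}
\|J_{s,t}\|\le e^{\La(t-s)+\alpha\ell},\qquad|\xi_t|_0\ge e^{\La t-\alpha\ell}|\xi_0|_0\qquad(0\le s\le t\le2\ell).
\ee
\end{lemma}

\begin{proof}
The trajectory is tame after a time $L=L(\rho)$. By \eqref{exp}, the variable $\Gamma(0,L)$ is bounded in probability. Apply Propositions \ref{fixed} and \ref{trans} on $[L,2\ell]$, with $\e$ and $\delta$ small compared with $\alpha$. For large $\ell$, the frequency condition at time $L$ holds with high probability, by \eqref{gam}. We obtain the first inequality in \eqref{reg}, and the second one at $t=2\ell$, both with $\alpha/2$ in place of $\alpha$. The second inequality for all $t$ follows from $|\xi_t|_0\ge|\xi_{2\ell}|_0/\|J_{t,2\ell}\|$.
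\end{proof}

Let $\tau$ be the first good time not earlier than $\ell$. Define
$$
\pi(t)=\sup\PP\{\tau>t\},\qquad I(T)=\ell^{-1}\int_\ell^{\ell+T}\pi(t)\,dt,
$$
where the supremum is over all good initial pairs. We assume that $\alpha\le\La/4$ and put $S=4\alpha\ell/\La$. Then \eqref{reg} implies that $|\xi_{\ell+S}|_0\ge e^{\La S/2}|\xi_\ell|_0$. So \eqref{ret} gives
\be\label{first}
\pi(\ell+S)\le\alpha+C/\rho .
\ee

\begin{lemma}\label{glue}
For any tame trajectory, any $T\ge\ell$ and any $\e\ge4\alpha$,
$$
\PP\bigl(\UU(T,\e)^c\bigr)\le C\e^{-1}\bigl(\alpha+\rho^{-1}+I(T)\bigr)^{1/2}.
$$
\end{lemma}

\begin{proof}
Take $\xi_0=e_1$, so that the initial pair is good when $|a_0|_1\le\rho$. Put $\tau_0=0$, and let $\tau_{n+1}$ be the first good time not earlier than $\tau_n+\ell$. Call the interval $[\tau_n,\tau_n+\ell]$ \emph{regular} if \eqref{reg} holds for the process restarted at $\tau_n$. Let $\mathcal B$ be the set of points of $[0,T]$ that lie in no regular interval. If $|a_0|_1>\rho$, we put $\mathcal B=[0,T]$.

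At most $2T/\ell$ of the times $\tau_n$ lie in $[0,T]$. By the strong Markov property and Lemma \ref{block},
$$
\E|\mathcal B|\le2T\bigl(\alpha+I(T)\bigr)+CT\rho^{-4}.
$$
Let $Z=(C_0+\La)\int_{\mathcal B}(1+|a_t|_0^2)\,dt$. Tameness and the Cauchy--Schwarz inequality give $\E Z\le CT(\alpha+\rho^{-1}+I(T))^{1/2}$. Using \eqref{reg} on the regular intervals and \eqref{gam} on $\mathcal B$, we obtain
$$
\|J_{s,t}\|\le e^{\La(t-s)+2\alpha T+Z},\qquad|\xi_T|_0\ge e^{\La T-2\alpha T-Z}.
$$
Thus $\UU(T,\e)$ holds whenever $Z\le\e T/2$, and Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Induction on time scales}
\begin{proposition}\label{ind}
There is $C>0$ such that $I(\infty)\le C(\alpha+\rho^{-1})$, provided that $\alpha$ and $\rho^{-1}$ are small, $\ell$ is large, and $\gamma$ is small.
\end{proposition}

\begin{proof}
Fix $\e_0=\min(\e_*,\La/(2C_*))$. Consider a good initial pair and a time $t\ge2\ell$. By \eqref{mom} and \eqref{exp}, outside an event of probability $C_\rho e^{-c't}$ we have
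\be\label{crude}
|a_t|_1\le e^{ct/n_1},\qquad2\Gamma(0,2t)+\log\rho\le C_5t .
\ee
Here $c'$ and $C_5$ are independent of $\rho$ and $\alpha$, since $\ell$ is large. Fix $M\ge4$ with $(M-2)\e_0\ge C_5$, and put $T=(M-2)t$.

If the first inequality in \eqref{crude} holds, then conditionally on $\FF_t$ the trajectory observed from the time $2t$ on is tame. The second inequality and \eqref{gam} give $|\xi_{2t}|_{-1}\ge e^{-\e_0T}|\xi_{2t}|_0$. If in addition $\tau>Mt$, then one of three things happens on $[2t,Mt]$:
\begin{itemize}
\item the event $\UU(T,\e_0)$ fails for this interval;
\item it holds, but the vector grows by a factor less than $e^{\La T/2}$;
\item the vector grows by at least this factor, although there is no good time.
\end{itemize}
We bound the conditional probabilities of these events by Lemma \ref{glue}, by Proposition \ref{trans} with $\delta=1/(4M)$, and by \eqref{ret}, respectively. Since $\{\tau>t\}\in\FF_t$, we get
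\be\label{rec}
\pi(Mt)\le\Bigl(\frac1{4M}+C\bigl(\alpha+\rho^{-1}+I((M-2)t)\bigr)^{1/2}\Bigr)\pi(t)+C_\rho e^{-c't}.
\ee
The smallness of $\gamma$ required here does not depend on $t$.

Let $t_j=2\ell M^j$ and $x_j=t_{j+1}\pi(t_j)/\ell$. By \eqref{first} and the monotonicity of $\pi$,
\be\label{sum}
x_0\le C(\alpha+\rho^{-1}),\qquad I(t_{j+1}-\ell)\le C(\alpha+\rho^{-1})+x_0+\dots+x_j .
\ee
Put $r_j=C_\rho t_{j+2}e^{-c't_j}/\ell$, and take $\ell$ so large that $\sum r_j\le\alpha$. We claim that $x_{j+1}\le x_j/2+r_j$ for all $j\ge0$.

Suppose that this is known for all indices less than $j$. Then $x_0+\dots+x_j\le2x_0+2\alpha$. By \eqref{sum}, we have $I((M-2)t_j)\le C(\alpha+\rho^{-1})$, with $C$ independent of $j$. If $\alpha$ and $\rho^{-1}$ are small, the factor in front of $\pi(t_j)$ in \eqref{rec} is therefore at most $1/(2M)$. This proves the claim for the index $j$. Letting $j\to\infty$ in \eqref{sum}, we obtain the proposition.
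\end{proof}

\subsection{Completion of the proof}
Let $\e\le\e_*$. By Proposition \ref{ind} and Lemma \ref{glue}, we can choose $\rho$, $\alpha$ and $\ell$ so that, for all small $\gamma$,
$$
\PP(\UU(T,\e))\ge3/4\quad\text{for all }T\ge\ell\text{ and all tame trajectories.}
$$
Fix $a_0\in X^1$ and $\xi_0\neq0$. The trajectory is tame after some time $L$, and $|\xi_L|_{-1}>0$ almost surely. Proposition \ref{trans} with $\delta=1/4$ gives
$$
\liminf_{T\to\infty}\PP\bigl\{|\xi_{L+T}|_0\ge e^{(\La-C_*\e)T}|\xi_L|_0\bigr\}\ge\tfrac12 .
$$
By Fatou's lemma, the event
$$
\mathcal A=\Bigl\{\limsup_{t\to\infty}t^{-1}\log|\xi_t|_0\ge\La-C_*\e\Bigr\}
$$
has probability at least $1/2$. This is true for every initial pair, so the Markov property gives $\PP(\mathcal A\,|\,\FF_t)\ge1/2$ for all $t$. By L\'evy's zero--one law, $\PP(\mathcal A)=1$. Since $\e$ is arbitrary, assertion (a) follows.

For $\La>0$, the lower bound in (b) follows from (a). For $\La=0$ it is immediate: by \eqref{gain}, $J_{0,t}$ is a compact perturbation of a unitary operator, so $\|J_{0,t}\|\ge1$.

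To prove the upper bound, we may assume by ergodic decomposition that the stationary measure is ergodic. The limit in (b) is then at most $T^{-1}\E\log\|J_{0,T}\|$ for any $T$. Stationary trajectories are tame, so $\E\,\Gamma(0,T)^2\le CT^2$. By Proposition \ref{fixed} and \eqref{gam}, for a fixed large $T$ and all small $\gamma$,
$$
T^{-1}\E\log\|J_{0,T}\|\le\La+\e+C\sqrt\delta .
$$
This proves Theorem \ref{T1}, and with it the Main Theorem.\qed

\section{Appendix}
\subsection{Proof of inequality \eqref{exp}}
Put $v=\gamma\p_tu$ and $\mathsf a=K\sqrt\gamma$, and consider the energy
$$
\mathcal E=\bigl\|v+\tfrac\gamma2u\bigr\|^2+\tfrac{\gamma^2}4\|u\|^2+\|\nabla u\|^2+2\mathsf a^{-2}\int_DF(\mathsf au)\,dx .
$$
Condition \eqref{f2} implies that $F(u)\ge-\nu_0u^2/2$. Together with \eqref{f1}, this gives
$$
c|a|_0^2\le\mathcal E\le C(|a|_0^2+|a|_0^4).
$$
By It\^o's formula,
$$
d\mathcal E=\Bigl(\sum_jb_j^2-\|v\|^2-\|\nabla u\|^2-\mathsf a^{-1}\int_Duf(\mathsf au)\,dx\Bigr)dt+d\mathcal M,
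$$
where $d\mathcal M=2\langle v+\frac\gamma2u,B\,dW\rangle$. Using \eqref{f2} once more, we obtain
\be\label{en}
d\mathcal E\le(C-c\mathcal E)\,dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\le C\mathcal E\,dt .
\ee
For any $\beta>0$, the exponential supermartingale inequality shows that, with probability at least $1-e^{-x}$, we have $\mathcal M_t\le\frac\beta2\langle\mathcal M\rangle_t+x/\beta$ for all $t$. We take $\beta$ small and integrate \eqref{en}. This gives \eqref{exp}.

Applying It\^o's formula to $\mathcal E^n$ and using the Burkholder inequality, we also deduce from \eqref{en} that, for every $n$,
\be\label{enmom}
\E\sup_{[t,t+2]}|a|_0^{2n}\le C_n\bigl(1+e^{-c_nt}|a_0|_0^{4n}\bigr).
\ee
The nonlinearity is locally Lipschitz in $X^0$, and $|g(u)|_1\le C|a|_0^2|a|_1$. So these bounds also give global well-posedness in $X^0$ and in $X^1$.

\subsection{Proof of inequality \eqref{mom}}
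We use the Strichartz estimate of Blair, Smith and Sogge \cite[Theorem 1.1]{BSS}, combined with the Duhamel formula. It states that a solution of $\p_t^2U-\Delta U=G$ in $D$ with the Dirichlet condition satisfies
\be\label{str}
\|U\|_{L^4(0,1;L^{12})}\le C\bigl(\|U(0)\|_{H^1}+\|\p_tU(0)\|+\|G\|_{L^1(0,1;L^2)}\bigr).
\ee

Let $Z_t=-i\int_0^te^{(i\Omega/\gamma-1/2)(t-r)}B\,dW$. By \eqref{b}, all moments of $\sup_{[t,t+2]}|Z|_1$ are bounded uniformly in $t$ and $\gamma$. Put
$$
\tilde a=a-Z,\qquad\Xi_j=1+\sup_{[j,j+2]}\bigl(|a|_0+|Z|_1\bigr).
$$
In the original time variable, $U=\Omega^{-1}\re\tilde a$ solves the wave equation with $G=-\gamma\p_tU-mU-\gamma g(u)$, and $\|g(u)\|\le C|a|_0^3$. We cover the slow interval $[j,j+1]$ by intervals of length $\gamma$ and apply \eqref{str} on each of them. Summing, we obtain
$$
\int_j^{j+1}\|u\|_{L^{12}}^4\,dt\le C\,\Xi_j^{12}.
$$

By the H\"older and Sobolev inequalities,
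$$
|g(u)|_1\le C\|u\|_{L^{12}}^2\|\nabla u\|_{L^3}\le C\|u\|_{L^{12}}^2|a|_0^{1/2}|a|_1^{1/2}.
$$
Therefore
$$
\p_t|\tilde a|_1\le-\tfrac14|\tilde a|_1+C\|u\|_{L^{12}}^4|a|_0+|Z|_1 .
$$
It follows that
$$
|a_t|_1\le e^{-t/4}|a_0|_1+C\sum_{0\le j\le t}e^{-(t-j)/4}\,\Xi_j^{13}.
$$
Combining this with \eqref{enmom} and Minkowski's inequality, we get \eqref{mom}.\qed

\end{document}
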